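# Counting exceptional isogenies and Picard rank jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charles proved that two elliptic curves over a number field have geometrically isogenous reductions at infinitely many primes. We prove that, over a field of degree $d$ and for all large $x$, at least $(c/d)\log x/\log\log x$ such primes have norm at most $x$, where $c>0$ is absolute. The same method applies to a K3 surface of geometric Picard rank $\rho\le 17$ with potentially good reduction everywhere: its Picard rank jumps at $\gg(\log x/\log\log x)^{2/(20-\rho)}$ primes of norm at most $x$. Both results are unconditional.

## 1. Introduction

Let $k$ be a number field of degree $d$, and let $E,E'$ be elliptic curves over $k$. Let $\pi_{E,E'}(x)$ be the number of primes $\mathfrak p$ of good reduction with $N\mathfrak p\le x$ at which the two reductions are geometrically isogenous.

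### Previous results

Charles [Ch18] proved that $\pi_{E,E'}(x)\to\infty$. His method was extended to abelian surfaces with real multiplication by Shankar and Tang [ST], and to GSpin Shimura varieties by Shankar, Shankar, Tang and Tayou [SSTT]. In particular, a K3 surface with potentially good reduction everywhere has infinitely many primes at which its Picard rank jumps. Tayou [Ta] removed the reduction hypothesis. These theorems give no rate of growth. The densities of the sets of jumping primes are studied in [Ch14] and [Hu], and they are often zero.

There are two recent quantitative works.

* Wang [Wa] treats certain non-CM curves $E/\mathbb Q$ and certain imaginary quadratic fields $K$. She proves that either $\gg\log x/(\log\log x)^3$ primes $p\le x$ have Frobenius field $K$, or there are infinitely many supersingular primes at which $K$ embeds in the endomorphism algebra. Her lower bound for the two kinds of primes together is conditional on a $p$-adic approximation conjecture.
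* The preprint [LB] gives a quantitative form of Charles's theorem. Its full text, including its bound, was not available to me, so I cannot compare that bound with Theorem A. Nothing below depends on it.

### New results

**Theorem A.** *There is an absolute constant $c>0$ with the following property. Let $E,E'$ be any elliptic curves over any number field $k$ of degree $d$.*

1. *For all sufficiently large $x$,*
$$\pi_{E,E'}(x)\ \ge\ \frac cd\cdot\frac{\log x}{\log\log x}.$$
2. *For all sufficiently large $X$, there are at least $cX$ primes of good reduction at which the reductions are linked by a geometric isogeny of degree at most $X$.*

Only the meaning of "sufficiently large" depends on the curves.

**Corollary B.** *Let $E$ be an elliptic curve over a number field and $K$ an imaginary quadratic field. There are $\gg_{E,K}\log x/\log\log x$ primes of norm at most $x$ at which $K$ embeds in the geometric endomorphism algebra of the reduction of $E$.*

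Thus Wang's dichotomy holds for every $E$ and $K$, with $(\log\log x)^3$ replaced by $\log\log x$. The lower bound for the combined count needs no conjecture.

**Theorem C.** *Let $S$ be a K3 surface over a number field $k$, of geometric Picard rank $\rho\le17$. Assume that $S$ has a smooth projective model over the ring of integers of some finite extension of $k$. Then, for all large $x$,*
$$\#\{\mathfrak p:\ N\mathfrak p\le x,\ \rho(S_{\overline{\mathbb F}_{\mathfrak p}})>\rho\}\ \gg_S\ \Big(\frac{\log x}{\log\log x}\Big)^{2/(20-\rho)} .$$

The case of interest is even $\rho$, since for odd $\rho$ the rank always jumps. When the jumping primes have density zero, I know of no earlier lower bound for their number in this generality. Theorem 5.1 gives the corresponding statement for GSpin Shimura varieties.

For non-isogenous non-CM curves over $\mathbb Q$, the expected order of $\pi_{E,E'}(x)$ is $\sqrt x/\log x$, and Theorem A is far from that. However, the $m$-th modular polynomial evaluated at $(j(E),j(E'))$ typically has logarithmic size about $m\log m$. So $\log x/\log\log x$ is the order one would get from knowing that *every* such value has a new prime factor.

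### Method

As in [Ch18], we compare the global size of Hecke intersections with their local contributions. As in [ST] and [SSTT], we express the local contributions as point counts in decreasing sequences of lattices. The idea of using the global bound to control short vectors is from [SSTT].

Two new arguments give the required uniformity in the prime.

* Each lattice whose short vectors span a space of small rank is charged to its minimum. The global bound is then applied once for each minimum, to all primes simultaneously.
* The lattices of full rank come from supersingular primes, and could a priori account for everything. Poisson summation *at a smaller scale* shows that the relevant ones account for at most half of the total.

Throughout, $p$ is the residue characteristic of $\mathfrak p$. Implied constants may depend on all the fixed data, except that those marked with a subscript $b$ depend only on $b$.

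## 2. A counting theorem for systems of lattices

Fix a number field $k$ and an integer $b\ge2$, and put $s=1+b/2$.

An *integral lattice* is a free $\mathbb Z$-module of finite rank with a positive definite quadratic form $Q$ taking integer values. Lengths and covolumes refer to the norm $\sqrt Q$. Put $(f,g)=Q(f+g)-Q(f)-Q(g)$. The *Gram determinant* of $f_1,\dots,f_r$ is the integer $\det((f_i,f_j))$. For independent vectors it equals $2^r\operatorname{covol}(\sum\mathbb Zf_i)^2$.

Let $\Sigma$ be a set of primes of $k$. Suppose that for each $\mathfrak p\in\Sigma$ we are given a weight $w_{\mathfrak p}>0$ and integral lattices
$$L_{\mathfrak p,1}\supseteq L_{\mathfrak p,2}\supseteq\cdots$$
of rank at most $b+2$, possibly zero. For $m\ge1$ put
$$I(m)=\sum_{\mathfrak p\in\Sigma}w_{\mathfrak p}\sum_{n\ge1}\#\{f\in L_{\mathfrak p,n}:Q(f)=m\},\qquad \theta(m)=\frac{I(m)}{m^{b/2}\log 2m}.$$
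We make three hypotheses, with constants $B,\kappa>0$.

* **(H1)** $\theta(m)\ll m^{1/4}$, and $\sum_{m\le X}\theta(m)^2\le(B^2+o(1))X$.
* **(H2)** $T(X):=\sum_{m\le X}I(m)\sim\kappa X^s\log X$.
* **(H3)** All but finitely many $\mathfrak p\in\Sigma$ are *regular*. This means that $w_{\mathfrak p}=\log N\mathfrak p$ and that, for every $n$:
  * $L_{\mathfrak p,1}/L_{\mathfrak p,n}$ is a finite $p$-group;
  * for $i=1,2$, the Gram determinant of any $b+i$ vectors of $L_{\mathfrak p,n}$ is divisible by $p^{in}$.

Let $P(X)$ be the finite set of $\mathfrak p\in\Sigma$ such that $L_{\mathfrak p,1}$ contains a vector with $0<Q(f)\le X$.

**Theorem 2.1.** *Assume (H1)–(H3). There is $\eta>0$, depending only on $b$ and $B/\kappa$, such that for all large $X$ the set $P(X)$ contains at least $\eta X$ primes with*
$$\log N\mathfrak p\le\eta^{-1}\kappa X^{b/2}\log X.$$
*Consequently, for all large $x$,*
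$$\#\{\mathfrak p\in\Sigma:N\mathfrak p\le x,\ L_{\mathfrak p,1}\ne0\}\ \ge\ \eta\Big(\frac{\eta\log x}{2\kappa\log\log x}\Big)^{2/b}.\tag{1}$$

We need two lemmas. Let $V_r$ be the volume of the unit ball in $\mathbb R^r$, and put $V=V_{b+2}=\pi^s/\Gamma(s+1)$.

**Lemma 2.2.** *Let $M$ be a Euclidean lattice of rank $r\geq 1$ with successive minima $\mu_1\le\dots\le\mu_r\le\sqrt X$. The number $R$ of its vectors of length at most $\sqrt X$ satisfies*
$$R\ll\frac{X^{r/2}}{\operatorname{covol}M}\ll\frac{X^{r/2}}{\mu_1\cdots\mu_r},\qquad R\le\frac{V_rX^{r/2}}{\operatorname{covol}M}+O\Big(\frac{X^{(r-1)/2}}{\mu_1\cdots\mu_{r-1}}\Big),$$
*with constants depending only on $r$.*

*Proof.* The covering radius is at most $r\mu_r$. So the Voronoi cells of the vectors being counted lie in the ball of radius $\sqrt X+r\mu_r$, and $R\le V_r(\sqrt X+r\mu_r)^r/\operatorname{covol}M$. Expand, and use $\mu_r\le\sqrt X$ together with Minkowski's inequality $\mu_1\cdots\mu_r\ll\operatorname{covol}M$. ∎

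**Lemma 2.3.** *Let $A(y)$ be the sum of $w_{\mathfrak p}/\operatorname{covol}L_{\mathfrak p,1}$ over the regular $\mathfrak p$ with $p\le y$ and $\operatorname{rank}L_{\mathfrak p,1}=b+2$. Then*
$$V A(y)\le(\kappa/s+o(1))\log y .$$

*Proof.* The Fourier transform of a Gaussian is positive. Hence, for a lattice $L$ of rank $b+2=2s$ and any $Y>0$, Poisson summation gives
$$\frac{(\pi Y)^s}{\operatorname{covol}L}\le1+\sum_{0\ne f\in L}e^{-Q(f)/Y}.$$
Apply this to the lattices occurring in $A(y)$, and sum with weights $w_{\mathfrak p}$. By Chebyshev's bound these weights add up to $O(y)$. Therefore
$$(\pi Y)^sA(y)\le O(y)+\sum_{m\ge1}I(m)e^{-m/Y}.$$
By (H2) and dominated convergence,
$$\sum_mI(m)e^{-m/Y}=\int_0^\infty T(Yt)e^{-t}\,dt\sim\kappa\,\Gamma(s+1)Y^s\log Y .$$
Now take $Y=y^{1/s}$. ∎

*Proof of Theorem 2.1.* Let $X$ be large and write $P=P(X)$. For a pair $\nu=(\mathfrak p,n)$, call $f\in L_\nu$ *short* if $0<Q(f)\le X$, and let $R_\nu$ be the number of short vectors. Then
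$$T(X)=\sum_\nu w_{\mathfrak p}R_\nu.\tag{2}$$
We consider only pairs with $R_\nu>0$. For these, $\mathfrak p\in P$.

Let $M_\nu$ be the intersection of $L_\nu$ with the rational span of its short vectors. Let $r_\nu$ be the rank of $M_\nu$, and let $m_\nu\le X$ be the least nonzero value of $Q$ on $M_\nu$. All successive minima of $M_\nu$ are at most $\sqrt X$, so Lemma 2.2 gives
$$R_\nu\ll_b(X/m_\nu)^{r_\nu/2}.\tag{3}$$

*Step 1: there are few distinct minima.* Let $\mathcal N$ be the set of all the integers $m_\nu$. We claim that
$$|\mathcal N|\le O_b(|P|)+O(\sqrt X\log X).\tag{4}$$

Fix $\mathfrak p$. The lattices $M_{\mathfrak p,n}$ decrease with $n$, so those of a given rank $r$ span the same space. By integrality and Hadamard's inequality, their covolumes lie in $[2^{-r/2},X^{r/2}]$.

A strict inclusion $M_{\mathfrak p,n'}\subsetneq M_{\mathfrak p,n}$ between two of them has index at least $2$. If $\mathfrak p$ is regular, the index is at least $p$, because the quotient embeds in $L_{\mathfrak p,n}/L_{\mathfrak p,n'}$.

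Thus each $\mathfrak p$ gives $O_b(\log X)$ distinct lattices $M_\nu$, and a regular $\mathfrak p$ with $p>\sqrt X$ gives only $O_b(1)$. The number of primes that are irregular or have $p\le\sqrt X$ is $O(\sqrt X)$. This proves (4).

*Step 2: pairs with $r_\nu\le b$.* By the definition of $I(m)$,
$$\sum_{\nu:\ m_\nu=m}w_{\mathfrak p}\le I(m).$$
Together with (3), this gives
$$\sum_{r_\nu\le b}w_{\mathfrak p}R_\nu\ll_b\sum_{m\in\mathcal N}(X/m)^{b/2}I(m)\le X^{b/2}\log(2X)\sum_{m\in\mathcal N}\theta(m).$$
By Cauchy–Schwarz, (H1) and (4), there is a constant $C_b$ depending only on $b$ such that
$$\sum_{r_\nu\le b}w_{\mathfrak p}R_\nu\le\Big(C_bB\sqrt{|P|/X}+o(1)\Big)X^s\log X.\tag{5}$$

*Step 3: pairs with $r_\nu\ge b+1$ and $\mathfrak p$ irregular.* A minimal vector of $L_{\mathfrak p,n}$ lies in each of $L_{\mathfrak p,1},\dots,L_{\mathfrak p,n}$. So (H1) gives
$$nw_{\mathfrak p}\le I(m_\nu)\ll m_\nu^{b/2+1/3}.$$
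By (3),
$$R_\nu\ll X^sm_\nu^{-(b+1)/2}\ll X^sn^{-\beta},\qquad\beta=\frac{b/2+1/2}{b/2+1/3}>1.$$
There are finitely many irregular primes, so these pairs contribute $O(X^s)$ to (2).

*Step 4: pairs with $r_\nu\ge b+1$ and $\mathfrak p$ regular.* In this step assume $|P|\le X$, and put $y=X\log X$.

By (H3) and Hadamard's inequality, the successive minima of $M_\nu$ satisfy $\mu_1\cdots\mu_{b+1}\gg p^{n/2}$. If $r_\nu=b+2$, then $M_\nu=L_\nu$ and $\operatorname{covol}L_\nu\gg p^n$. Lemma 2.2 therefore gives
$$R_\nu\le\mathbf 1_{r_\nu=b+2}\frac{VX^s}{\operatorname{covol}L_\nu}+O\big(X^{s-1/2}p^{-n/2}\big).$$

The error terms contribute to (2) at most a constant times
$$X^{s-1/2}\sum_{\mathfrak p\in P}\frac{\log p}{\sqrt p}\ll X^{s-1/2}\Big(\sqrt y+|P|\frac{\log y}{\sqrt y}\Big)\ll X^s\sqrt{\log X}.$$
Here we split the sum at $p=y$ and used Chebyshev's bound. The main terms fall into three groups.

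* Those with $n\ge2$ contribute $\ll X^s\sum_p p^{-2}\log p\ll X^s$.
* Those with $n=1$ and $p>y$ contribute $\ll X^s|P|(\log y)/y\ll X^s$.
* Those with $n=1$ and $p\le y$ contribute at most $VX^sA(y)$.

By Lemma 2.3, the total contribution of this step is at most $(\kappa/s+o(1))X^s\log X$.

*Step 5: conclusion.* If $|P|\le X$, then (H2), (2) and Steps 2–4 give
$$\kappa\le C_bB\sqrt{|P|/X}+\kappa/s+o(1).$$
Define $\eta$ by $3\eta=\min\{1,(\kappa/(4C_bB))^2\}$. Since $s\ge2$, we obtain $|P|\ge3\eta X$ for large $X$. This inequality also holds when $|P|>X$.

For large $X$, every $\mathfrak p\in P$ with $\log N\mathfrak p>\eta^{-1}\kappa X^{b/2}\log X$ is regular, and it contributes at least $\log N\mathfrak p$ to (2). By (H2), there are at most $2\eta X$ such primes. This proves the first assertion. To obtain (1), take
$$X=\Big(\frac{\eta\log x}{2\kappa\log\log x}\Big)^{2/b}.\qquad∎$$

The next lemma will be used to verify (H3).

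**Lemma 2.4.** *Let $W$ be a discrete valuation ring with uniformizer $p$, and let $L$ be an integral lattice. Suppose there are an additive map $\phi:L\to(W/p^n)^b$ and a quadratic form $q$ on $(W/p^n)^b$ such that $Q(f)=q(\phi(f))$ in $W/p^n$ for all $f$. Then the Gram determinant of any $b+i$ vectors of $L$ is divisible by $p^{in}$.*

*Proof.* Lift to $W$ the images of the vectors and the bilinear form of $q$. This writes the Gram matrix as $G_0+p^nG_1$, with $G_0,G_1$ over $W$ and $\operatorname{rank}G_0\le b$. Expand the determinant by multilinearity in the columns. Every nonzero term uses at least $i$ columns of $p^nG_1$. ∎

## 3. The size of values of modular polynomials

In this section $E,E'$ are not geometrically isogenous, and $j,j'\in k$ are their invariants.

Let $J$ be the modular invariant on the upper half-plane $\mathbb H$, let $\Gamma=\mathrm{SL}_2(\mathbb Z)$, and let $\mathrm M_m$ be the set of integer $2\times2$ matrices of determinant $m$. The set $\Gamma\backslash \mathrm M_m$ has $\sigma(m)=\sum_{a\mid m}a$ elements, represented by
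$$\begin{pmatrix}a&t\\0&a'\end{pmatrix},\qquad aa'=m,\quad a>0,\quad 0\le t<a'.\tag{6}$$
The modular polynomial $F_m$ is defined by
$$F_m(J(z),Y)=\prod_{\gamma\in\Gamma\backslash \mathrm M_m}(Y-J(\gamma z)).$$
It has integer coefficients and degree $\sigma(m)$ in each variable. By our assumption, $F_m(j,j')\ne0$ for all $m$.

Let $\Sigma$ be the set of primes at which both $j$ and $j'$ are integral. Put
$$D(m)=\sum_{\mathfrak p\in\Sigma}\operatorname{ord}_{\mathfrak p}F_m(j,j')\cdot\log N\mathfrak p\ \ge0.$$

**Proposition 3.1.** *We have*
$$D(m)\le6d\,\sigma(m)\log m+O(\sigma(m)\log\log3m)$$
*and*
$$\sum_{m\le X}D(m)\sim\frac{\pi^2d}2X^2\log X.$$

The main term comes from the height computation of Cohen [Co] and Autissier [Au]. We give a direct proof of everything needed.

We use the classical estimate $\sum_{m\le X}\sigma(m)\sim\pi^2X^2/12$, and also
$$\sum_{m\le X}\Big(\frac{\sigma(m)}m\Big)^2\le\sum_{a,a'\ge1}\frac X{aa'\operatorname{lcm}(a,a')}\le\zeta(3/2)^2X.\tag{7}$$
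Put $\lambda(m)=\sum_{aa'=m}a'\log(a'/a)$. Then $\sigma(m)\log m-\lambda(m)=2\sum_{aa'=m}a'\log a$. Hence
$$\lambda(m)\le\sigma(m)\log m,\qquad\sum_{m\le X}\big(\sigma(m)\log m-\lambda(m)\big)\ll X^2.\tag{8}$$

### Archimedean places

Fix an embedding $k\subset\mathbb C$, and choose $\tau,\tau'\in\mathbb H$ with $J(\tau)=j$ and $J(\tau')=j'$. Put
$$\delta(z)=\frac{|z-\tau'|}{|z-\overline{\tau'}|},\qquad U(m)=\sum_{\gamma\in \mathrm M_m}\log^+\frac1{2\delta(\gamma\tau)} .$$
Since $F_m(j,j')\ne0$, none of the numbers $\delta(\gamma\tau)$ is zero.

**Lemma 3.2.** *We have*
$$-3U(m)-O(\sigma(m))\ \le\ \log|F_m(j,j')|-6\lambda(m)\ \le\ O(\sigma(m)\log\log3m).$$

*Proof.* Let $\Delta=q\prod(1-q^n)^{24}$, and put $H(z)=-\log(|\Delta(z)|(\operatorname{Im}z)^6)$. This function is $\Gamma$-invariant.

The product of $\Delta(\gamma z)$ over the matrices (6) is a modular form of weight $12\sigma(m)$. It has no zero in $\mathbb H$, and its leading coefficient has modulus $1$. So its modulus is $|\Delta(z)|^{\sigma(m)}$. Since $\operatorname{Im}\gamma\tau=(a/a')\operatorname{Im}\tau$ for these matrices, we get
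$$\sum_{\gamma\in\Gamma\backslash \mathrm M_m}H(\gamma\tau)=\sigma(m)H(\tau)+6\lambda(m).\tag{9}$$
With $g(z)=\log|J(z)-j'|-H(z)$, it follows that
$$\log|F_m(j,j')|=6\lambda(m)+\sigma(m)H(\tau)+\sum_{\gamma\in\Gamma\backslash \mathrm M_m}g(\gamma\tau).$$

As $y=\operatorname{Im}z\to\infty$, we have $H(z)=2\pi y-6\log y+O(1)$ and $g(z)=6\log y+O(1)$. Choose $C$ with $H+C\ge1$. Then $g\le6\log(H+C)+O(1)$ everywhere. The upper bound now follows from the concavity of the logarithm, (9) and (8).

The function $g$ is bounded below outside any $\Gamma$-invariant neighbourhood of $\Gamma\tau'$, and $J-j'$ vanishes to order at most $3$ at $\tau'$. Therefore
$$g(z)\ge-O(1)-3\sum_{\alpha\in\Gamma}\log^+\frac1{2\delta(\alpha z)} .$$
This gives the lower bound. ∎

**Lemma 3.3.** *There are sets $\mathcal B_X$ of $o(X)$ integers such that*
$$\sum_{m\le X,\ m\notin\mathcal B_X}U(m)\ll X^2.$$

*Proof.* For a real matrix $\gamma=\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}$ put
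$$u_+(\gamma)=\frac{a_1\tau+a_2-\overline{\tau'}(a_3\tau+a_4)}{2\sqrt{\operatorname{Im}\tau\operatorname{Im}\tau'}},\qquad u_-(\gamma)=\frac{a_1\tau+a_2-\tau'(a_3\tau+a_4)}{2\sqrt{\operatorname{Im}\tau\operatorname{Im}\tau'}}.$$
The map $(u_+,u_-)$ identifies $\mathrm{Mat}_2(\mathbb R)$ with $\mathbb C^2$, and identifies $\mathrm{Mat}_2(\mathbb Z)$ with a fixed Euclidean lattice $\Lambda\subset\mathbb C^2$. Direct calculation gives $\det\gamma=|u_+|^2-|u_-|^2$. When $\det\gamma>0$, we also have $\delta(\gamma\tau)=|u_-|/|u_+|$.

For $0<t\le1/2$, let $\mathcal G(t)$ be the set of $\gamma\in\Lambda$ with $1\le\det\gamma\le X$ and $\delta(\gamma\tau)\le t$. Its elements satisfy $|u_+|\le2\sqrt X$ and $|u_-|\le2t\sqrt X$. Covering this polydisc by unit cubes gives
$$|\mathcal G(t)|\ll X+t^2X^2.$$
Put $\mathcal G=\mathcal G(X^{-2})$, and let $\mathcal B_X$ be the set of determinants of elements of $\mathcal G$. Then
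$$\sum_{m\le X,\ m\notin\mathcal B_X}U(m)\le\int_{X^{-2}}^{1/2}|\mathcal G(t)|\frac{dt}t\ll X^2.$$

It remains to prove that $|\mathcal G|=o(X)$. Elements of $\mathcal G$ have length at most $3\sqrt X$, and they lie within $2X^{-3/2}$ of the real plane $u_-=0$. So the exterior product of any three of them has norm $O(X^{-1/2})$. It lies in the lattice $\bigwedge^3\Lambda$, so it is zero for large $X$. Thus $\mathcal G$ generates a lattice $M$ of rank at most $2$.

If the rank is at most $1$, then $|\mathcal G|\ll\sqrt X$. If the rank is $2$, Lemma 2.2 gives $|\mathcal G|\ll X/\operatorname{covol}M$. It therefore suffices to show that $\operatorname{covol}M\to\infty$ along the values of $X$ for which the rank is $2$.

Suppose not. The lattice $\Lambda$ has only finitely many rank $2$ sublattices of bounded covolume, so a single $M$ occurs for arbitrarily large $X$. The function $u_-$ is not identically zero on $M$, because it does not vanish at any element of $\mathcal G$. Hence $\mathcal G$ lies in a rectangle of $M\otimes\mathbb R$, centred at $0$, with sides $O(X^{1/2})$ and $O(X^{-3/2})$. Its area tends to $0$, so for large $X$ it cannot contain two independent vectors of $M$. This is a contradiction. ∎

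### Proof of Proposition 3.1

Let $|\cdot|_v$ extend the standard absolute values of $\mathbb Q$, and let $d_v$ be the local degrees. By the product formula,
$$D(m)=\sum_{v\notin\Sigma}d_v\log|F_m(j,j')|_v.$$
This is a sum over a fixed finite set of places, which includes the archimedean ones.

At a finite place,
$$\log|F_m(j,j')|_v\le\sigma(m)(\log^+|j|_v+\log^+|j'|_v).$$
With Lemma 3.2 and (8), this proves the first assertion. Summing over $m$ gives the upper bound in the second.

For the lower bound, let $v\notin\Sigma$ be a finite place. We claim that $|F_m(j,j')|_v\ge1$ for all but $O(\sqrt X)$ integers $m\le X$.

If $|j|_v\le1<|j'|_v$, the claim holds because all roots of $F_m(j,Y)$ are $v$-integral. If $|j|_v>1$, we argue as in [Ch18]. By Tate uniformization, each root has absolute value $|j|_v^{a/a'}>1$ for some factorization $aa'=m$. Its distance from $j'$ therefore exceeds $1$ unless $|j'|_v=|j|_v^{a/a'}$. This equality determines the ratio $a/a'$, and then $m=(a/a')a'^2$ takes only $O(\sqrt X)$ values up to $X$. The claim follows.

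Discard these integers, together with the sets $\mathcal B_X$ for all archimedean places. We discard $o(X)$ integers in all, and $D(m)\ge0$ for each of them. By (7) and Cauchy–Schwarz, the sum of $\sigma(m)\log m$ over the discarded integers is $o(X^2\log X)$. Summing over the remaining $m$, and using Lemma 3.2, Lemma 3.3 and (8), gives
$$\sum_{m\le X}D(m)\ge6d\sum_{m\le X}\sigma(m)\log m-o(X^2\log X).$$
The right side is asymptotic to $\frac{\pi^2d}2X^2\log X$. ∎

## 4. Proofs of Theorem A and Corollary B

We use the following known formula; see [GZ, §2], [GK] and [Gö, §4].

**Lemma 4.1.** *Let $W$ be a complete discrete valuation ring of characteristic $0$, with uniformizer $\varpi$ and residue field $\overline{\mathbb F}_p$. Let $E,E'$ be elliptic curves over $W$ with invariants $j,j'$, and suppose $F_m(j,j')\neq0$. Then*
$$\operatorname{ord}_\varpi F_m(j,j')=\frac12\sum_{n\ge1}\#\{f\in\operatorname{Hom}_{W/\varpi^n}(E,E'):\deg f=m\}.$$

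Since we need the case $p\mid m$, we recall the argument. A subscript $0$ denotes the closed fibre.

*Proof.* The finite flat subgroups of $E$ of order $m$ are classified by a finite flat $W$-algebra $R$ [KM, §§6.5, 6.8]. Let $\mathcal E/R$ be the universal quotient. Then $F_m(j,j')=\operatorname{Norm}_{R/W}(j'-j(\mathcal E))$. A local factor $R_i$ of $R$ contributes a unit unless the closed fibre $\mathcal E_0$ over it is isomorphic to $E'_0$.

Let $W[[t]]$ be the deformation ring of $E'_0$, with $t=0$ corresponding to $E'$. The group $G=\operatorname{Aut}(E'_0)/\{\pm1\}$ acts faithfully on it. The ring of invariants is the completed local ring of the $j$-line [KM, §8.2], and it is also $W[[\prod_{g\in G}g(t)]]$. So $j(t)-j'$ is a unit times $\prod_g g(t)$.

Each isomorphism $\iota:\mathcal E_0\to E'_0$, taken up to sign, gives a deformation parameter $t_\iota\in R_i$. Hence $j(\mathcal E)-j'$ is a unit times $\prod_\iota t_\iota$ in $R_i$.

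Let $f:E_0\to\mathcal E_0\to E'_0$ be the isogeny defined by $(i,\iota)$. Every isogeny of degree $m$ arises exactly once in this way, up to sign. The ring $R_i/(t_\iota)$ represents the liftings of $f$ to an isogeny from $E$ to $E'$. By rigidity it equals $W/\varpi^{n(f)}$, where $n(f)$ is the largest $n$ such that $f$ lifts modulo $\varpi^n$. Therefore
$$\operatorname{ord}_\varpi\operatorname{Norm}_{R_i/W}(t_\iota)=\operatorname{length}R_i/(t_\iota)=n(f).$$
Summing over $(i,\iota)$ gives the formula. ∎

*Proof of Theorem A.* If $E$ and $E'$ are geometrically isogenous, then an isogeny of one fixed degree exists at every good prime, and there is nothing to prove. Assume they are not, and use the notation of §3.

For $\mathfrak p\in\Sigma$, both curves have potentially good reduction. Choose a finite extension of the completed maximal unramified extension of $k_{\mathfrak p}$ over which both have good reduction. Let $e_{\mathfrak p}$ be its degree, $W_{\mathfrak p}$ its ring of integers, and $\varpi$ a uniformizer. Take $e_{\mathfrak p}=1$ at the primes of good reduction. Put
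$$L_{\mathfrak p,n}=\operatorname{Hom}_{W_{\mathfrak p}/\varpi^n}(E,E'),\qquad Q=\deg,\qquad w_{\mathfrak p}=\frac{\log N\mathfrak p}{e_{\mathfrak p}}.$$
These are integral lattices of rank at most $4$. By Drinfeld's rigidity lemma [Ka, Lemma 1.1.3], the reduction maps $L_{\mathfrak p,n}\to L_{\mathfrak p,1}$ are injective, with cokernel killed by a power of $p$.

We apply Theorem 2.1 with $b=2$. By Lemma 4.1, $I(m)=2D(m)$. Proposition 3.1 then gives (H2) with $\kappa=\pi^2d$. It also gives $\theta(m)\le(12d+o(1))\sigma(m)/m$. By (7), (H1) holds with $B=12\zeta(3/2)d$.

For (H3), let $\mathfrak p$ be a good prime that is unramified over $\mathbb Q$. Choose bases of the Lie algebras of $E$ and $E'$ over $W_{\mathfrak p}$, and write $\hat f$ for the dual of $f$. The map
$$L_{\mathfrak p,n}\to(W_{\mathfrak p}/p^n)^2,\qquad f\mapsto(\operatorname{Lie}f,\operatorname{Lie}\hat f)$$
is additive. Since $\hat f f=[\deg f]$, we have $\deg f=\operatorname{Lie}f\cdot\operatorname{Lie}\hat f$ in $W_{\mathfrak p}/p^n$. By Lemma 2.4, $\mathfrak p$ is regular.

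The ratio $B/\kappa$ is absolute, so the constant $\eta$ in Theorem 2.1 is absolute. After removing the finitely many primes of bad reduction, the first assertion of that theorem gives part 2, and (1) gives part 1. We may take $c=\eta^2/(4\pi^2)$. ∎

*Proof of Corollary B.* Let $E$ be defined over $k$. Choose a finite extension $k'/k$ and an elliptic curve $E'/k'$ with complex multiplication by $K$. At each prime of $k'$ counted by $\pi_{E,E'}(x)$, the field $K$ embeds in the geometric endomorphism algebra of the reduction of $E$. The prime of $k$ below it has norm at most $x$, and it arises at most $[k':k]$ times. Now apply Theorem A. ∎

**Remark.** The constant in Lemma 2.3 is sharp. At a common supersingular prime, $\operatorname{covol}L_{\mathfrak p,1}=p/4$. For $k=\mathbb Q$, the lemma therefore says that the sum of $(\log p)/p$ over the common supersingular primes $p\le y$ is at most $(\frac14+o(1))\log y$. Equality holds for two CM curves with different CM fields.

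## 5. GSpin Shimura varieties and K3 surfaces

We use the setting of [SSTT]. Let $(L,Q)$ be a quadratic lattice of signature $(b,2)$ with $b\ge3$, maximal among the lattices in $L_{\mathbb Q}$ on which $Q$ is integer-valued. Let $\mathcal M$ be the integral model over $\mathbb Z$ of its GSpin Shimura variety [AGHM]. The special divisor $\mathcal Z(m)$ parametrizes the special endomorphisms $f$ of the Kuga–Satake abelian scheme with $f\circ f=[m]$.

**Theorem 5.1.** *Let $\mathcal Y\in\mathcal M(\mathcal O_k)$, and assume that its generic point lies on no $\mathcal Z(m)$. For all large $x$, the number of primes $\mathfrak p$ with $N\mathfrak p\le x$ modulo which $\mathcal Y$ lies on some $\mathcal Z(m)$ is*
$$\gg(\log x/\log\log x)^{2/b}.$$

*Proof.* Let $W_{\mathfrak p}$ be the ring of integers of the completed maximal unramified extension of $k_{\mathfrak p}$. Let $L_{\mathfrak p,n}$ be the lattice of special endomorphisms of the Kuga–Satake abelian scheme of $\mathcal Y$ over $W_{\mathfrak p}/\mathfrak p^n$, with the form defined by $f\circ f=[Q(f)]$. Take $\Sigma$ to be the set of all primes, and put $w_{\mathfrak p}=\log N\mathfrak p$.

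The estimates of [SSTT] concern integers $m$ represented by $L$. This is no restriction. By Meyer's theorem, $L$ has a primitive isotropic vector $e$. If $(e,L)=a\mathbb Z$ with $a>0$, then $Q$ is integer-valued on $L+\mathbb Ze/a$, so $a=1$ by maximality. Choosing $f$ with $(e,f)=1$, we see that $Q(f+te)=Q(f)+t$ takes every integer value.

We quote three results from [SSTT].

**(a)** [SSTT, §7] The $L_{\mathfrak p,n}$ form a decreasing sequence of positive definite lattices of rank at most $b+2$. The local intersection number is
$$(\mathcal Y.\mathcal Z(m))_{\mathfrak p}=\sum_{n\ge1}\#\{f\in L_{\mathfrak p,n}:Q(f)=m\}.$$

**(b)** [SSTT, §3] Let $\Phi_m$ be Bruinier's Green function for $\mathcal Z(m)$. The modularity theorem of Howard and Madapusi Pera gives
$$\sum_{\iota:k\hookrightarrow\mathbb C}\Phi_m(\mathcal Y^\iota)+\sum_{\mathfrak p}(\mathcal Y.\mathcal Z(m))_{\mathfrak p}\log N\mathfrak p=O(m^{b/2}).$$

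**(c)** [SSTT, §§5–6] For each $\iota$,
$$\Phi_m(\mathcal Y^\iota)=-|c(m)|\log m+A_\iota(m)+o(m^{b/2}\log m).$$
Here $A_\iota(m)\ge0$ for all $m$, and $A_\iota(m)=o(m^{b/2}\log m)$ outside a set of integers of density zero. The number $c(m)$ is the $m$-th coefficient of the Eisenstein series of weight $1+b/2$ attached to $L$.

By [BK], $|c(m)|=C_Lm^{b/2}\mathfrak S(m)$, where $C_L>0$ is a constant and $\mathfrak S(m)$ is the product of the local representation densities. Equivalently, $\mathfrak S(m)$ is the singular series
$$\mathfrak S(m)=\sum_{q\ge1}q^{-(b+2)}\sum_{a\in(\mathbb Z/q)^\times}\ \sum_{f\in L/qL}e^{2\pi ia(Q(f)-m)/q}.$$
By the usual bound for Gauss sums, the $q$-th term is $O(q^{-b/2})$ uniformly in $m$. That term is periodic in $m$, and it has mean zero if $q>1$. As $b\ge3$, it follows that $\mathfrak S$ is bounded and has mean value $1$.

Combining (a), (b) and (c) gives
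$$0\le I(m)\le\big(dC_L\mathfrak S(m)+o(1)\big)m^{b/2}\log m,$$
and the upper bound is an asymptotic equality outside a set of density zero. So $\theta$ is bounded, which gives (H1). Partial summation gives (H2) with $\kappa=dC_L/s$.

For (H3), let $p$ be odd, unramified in $k$, and prime to the discriminant of $L$. By Drinfeld's lemma, any $f\in L_{\mathfrak p,1}$ lifts modulo $p^n$ after multiplication by a power of $p$. The lift is special, because this can be checked at a geometric point [AGHM, Proposition 4.3.4]. So $L_{\mathfrak p,1}/L_{\mathfrak p,n}$ is a finite $p$-group.

By [AGHM, §4.3], $\mathcal M_{\mathbb Z_{(p)}}$ carries a vector bundle $\mathbf V_{\rm dR}$ of rank $b+2$ with a nondegenerate quadratic form. Its Hodge filtration consists of an isotropic line subbundle $F^1$ and $F^0=(F^1)^\perp$. The de Rham realization of a special endomorphism $f$ is a section of $F^0$ on which the form takes the value $Q(f)$.

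The form on $F^0$ factors through $F^0/F^1$, whose pullback to $W_{\mathfrak p}/p^n$ is free of rank $b$. So Lemma 2.4 applies, and $\mathfrak p$ is regular. The theorem now follows from (1). ∎

*Proof of Theorem C.* As in the proof of Corollary B, we may replace $k$ by a finite extension. The transcendental lattice of $S$, with its sign reversed, has signature $(b,2)$ with $b=20-\rho\ge3$. Let $L$ be a maximal lattice containing it.

As in [SSTT, §9], after a finite extension the Kuga–Satake construction and the reduction hypothesis give a point $\mathcal Y\in\mathcal M(\mathcal O_k)$. Its $\ell$-adic realization is the transcendental part $T_\ell$ of $H^2(S_{\bar k},\mathbb Q_\ell(1))$. Its generic point lies on no special divisor, because the transcendental lattice contains no nonzero Hodge class.

Suppose that $\mathfrak p\nmid2\ell$ and $L_{\mathfrak p,1}\neq0$. A nonzero special endomorphism gives a nonzero vector of $T_\ell$ fixed by a power of Frobenius. By the Tate conjecture for K3 surfaces in odd characteristic [MP], the reduction of $S$ has geometric Picard rank greater than $\rho$. Theorem 5.1 gives the result. ∎
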